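\documentclass[11pt]{amsart}
\title[Blow-ups of solvmanifolds]
{The $\partial\bar\partial$-lemma and blow-ups of solvmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\partial\bar\partial}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Bl}{Bl}

\begin{document}

\begin{abstract}
We construct solvmanifolds which satisfy the $\ddb$-lemma although they are fibred in non-toral nilmanifolds.
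By blowing them up, we prove that the $\ddb$-lemma is not a bimeromorphic invariant in any dimension $n\ge 4$, and that the $E_{1}$-degeneration of the Fr\"olicher spectral sequence is not one in any dimension $n\ge 5$; both bounds are optimal.
More generally, every finite collection of zigzags occurs, after a diagonal shift, on a blow-up of a power of one $4$-dimensional $\ddb$-manifold with trivial canonical bundle.
We also show that the $\ddb$-lemma passes neither to smooth surfaces in simply connected threefolds nor to the bases of holomorphic submersions.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a compact complex manifold.
It is called a $\ddb$-manifold if it satisfies the $\ddb$-lemma
\[{\rm Ker}\,\partial\cap {\rm Ker}\,\db\cap {\rm Im}\, d={\rm Im}\,\ddb .\]
This condition gives the Hodge decomposition, the Hodge symmetry and formality without reference to a metric.
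In \cite{DGMS}, Deligne, Griffiths, Morgan and Sullivan prove that $M$ is a $\ddb$-manifold if some smooth modification of $M$ is one.
Hence all manifolds bimeromorphic to K\"ahler manifolds are $\ddb$-manifolds.
The converse direction is a well-known problem (see \cite{Al}, \cite{ASTT}, \cite{RYY}, \cite{Me}):
\begin{quote}
\emph{Is the $\ddb$-lemma a bimeromorphic invariant?}
\end{quote}
By the blow-up formulas of \cite{RYY}, \cite{YY}, \cite{ASTT} and \cite{Stb}, the answer is affirmative in dimension at most $3$, and the general problem is equivalent to asking whether submanifolds of $\ddb$-manifolds are $\ddb$-manifolds (see \cite{Me}).
The same formulas show that the $E_{1}$-degeneration of the Fr\"olicher spectral sequence is a bimeromorphic invariant in dimension at most $4$.
We know of no earlier answer in higher dimensions.

Nilmanifolds and solvmanifolds are natural test cases.
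The Dolbeault cohomology of a nilmanifold with a left-invariant complex structure is computed by its Lie algebra (\cite{Sak}, \cite{CF}, and \cite{HST} in general), but only the tori among them are $\ddb$-manifolds (\cite{H}).
For solvmanifolds of splitting type, which are quotients of groups $\C^{s}\ltimes N$ with $N$ nilpotent, Kasuya gives finite-dimensional models of the Dolbeault complex in \cite{Kd} and of the algebra of poly-vector fields in \cite{Kg}.
Taking $N$ abelian, he obtains non-K\"ahler solvmanifolds with the Hodge symmetry and decomposition and with smooth generalized Kuranishi spaces (\cite{KH}, \cite[Section 8]{Kg}; see also \cite{AK}).
These examples are fibred in complex tori.

The starting point of this paper is that $N$ need not be abelian.
The total space can satisfy the $\ddb$-lemma while the fibre does not.
We construct a $4$-dimensional solvmanifold $X$ of this kind with trivial canonical bundle (Theorem \ref{XDD}), and we prove the following results.
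\begin{itemize}
\item For every $n\ge 4$, there is an $n$-dimensional $\ddb$-manifold with trivial canonical bundle whose blow-up along a smooth surface is not a $\ddb$-manifold.
For every $n\ge 5$, a blow-up can also destroy the $E_{1}$-degeneration.
This settles both problems in all remaining dimensions. (Theorem \ref{MAIN})
\item The failure can be arbitrarily complicated.
Every finite collection of zigzags occurs, after a diagonal shift, in the double complex of a blow-up of a power of $X$.
In particular, a single blow-up of a $\ddb$-manifold can create a non-zero Fr\"olicher differential on any given page. (Theorem \ref{UNIV}, Corollary \ref{PAGE})
\item There is a simply connected $\ddb$-threefold which contains a smooth non-K\"ahler surface.
Hence the bimeromorphic invariance of the $\ddb$-lemma also fails for simply connected manifolds of every dimension $n\ge 4$. (Theorem \ref{SC}, Corollary \ref{SCB})
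\item Every finitely generated torsion-free nilpotent group is contained in the fundamental group of a $\ddb$-solvmanifold.
There is a holomorphic submersion from a $\ddb$-manifold onto a manifold whose Fr\"olicher spectral sequence does not degenerate at $E_{1}$. (Theorem \ref{HIGH}, \ref{QUOT})
\end{itemize}

Our method is to choose the monodromy so that the invariant forms of the fibre consist of dots and squares.
It was known that this can happen for a finite group acting on the Iwasawa manifold.
Angella, Suwa, Tardini and Tomassini \cite{ASTT} and Sferruzza and Tomassini \cite{ST} use it to obtain $\ddb$-threefolds by resolving the quotient.
These are the closest earlier works, and Section \ref{SSC} follows their construction.
If the group is used as monodromy over a torus, as for bielliptic surfaces, then the nilmanifold itself survives as a submanifold.
For groups of higher step we use units of a number field as monodromy (compare \cite{SY} and the examples in \cite{Kg}), together with Kostant's theorem \cite{Kos}.

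\section{Notation and Conventions}

$\bullet$ Dimensions are complex dimensions, and $i=\sqrt{-1}$.

$\bullet$ A ``double complex'' is a bigraded $\C$-vector space, non-zero in only finitely many bidegrees, with anti-commuting differentials $\partial$ and $\db$ of bidegrees $(1,0)$ and $(0,1)$.
We denote by $D[k]$ the translate of $D$ by $(k,k)$.

$\bullet$ An ``$E_{1}$-isomorphism'' is a morphism of double complexes which induces isomorphisms on both the $\partial$-cohomology and the $\db$-cohomology.

$\bullet$ $A(M)$ is the double complex of smooth forms on a complex manifold $M$, and $\Bl_{S}M$ is the blow-up of $M$ along a closed submanifold $S$.

$\bullet$ For a Lie group $N$ with a left-invariant complex structure, $\Lambda(N)$ is the double complex of left-invariant forms.
Lattices act on the left.

\section{Double complexes of complex manifolds}
A \emph{square} is a double complex with a basis $a,\partial a,\db a,\ddb a$, where $a$ is bihomogeneous.
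A \emph{zigzag} of length $\ell+1$ is a double complex with a bihomogeneous basis $m_{0},\dots,m_{\ell}$ arranged as
\[m_{0}\rightarrow m_{1}\leftarrow m_{2}\rightarrow\cdots\qquad\text{or}\qquad m_{0}\leftarrow m_{1}\rightarrow m_{2}\leftarrow\cdots .\]
Here the arrows are alternately $\partial$ and $\db$, each arrow sends its source to a non-zero multiple of its target, and all other differentials of basis elements are $0$.
A zigzag of length $1$ is called a \emph{dot}.
Any other zigzag is determined, up to translation, by its length and by the direction and the label ($\partial$ or $\db$) of its first arrow.

\begin{theorem}{\rm (\cite{KQ}, \cite{Sts}, \cite[Section 5]{DGMS})}\label{STR}
Every double complex $D$ is a direct sum of squares and zigzags.
The multiplicity $\mult_{Z}D$ of a zigzag $Z$ is independent of the decomposition and is preserved by $E_{1}$-isomorphisms.
For a compact complex manifold $M$, the double complex $A(M)$ contains finitely many zigzags, and we have:
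\begin{enumerate}
\item $M$ is a $\ddb$-manifold if and only if all these zigzags are dots.
\item For $r\ge 1$, the differential $d_{r}$ of the Fr\"olicher spectral sequence is non-zero if and only if one of these zigzags has length $2r$.
\end{enumerate}
\end{theorem}

By the K\"unneth formula, $A(M)\otimes A(M')\to A(M\times M')$ is an $E_{1}$-isomorphism for compact $M$ and $M'$.
Tensor products of dots and squares are sums of dots and squares.
Hence products of $\ddb$-manifolds are $\ddb$-manifolds.

\begin{theorem}{\rm (\cite{Stb})}\label{BLOW}
Let $S$ be a closed submanifold of codimension $c\ge 2$ in a compact complex manifold $M$.
Then for every zigzag $Z$ we have
\[\mult_{Z}A(\Bl_{S}M)=\mult_{Z}A(M)+\sum_{j=1}^{c-1}\mult_{Z}\bigl(A(S)[j]\bigr).\]
\end{theorem}

For nilmanifolds we need only the following classical cases of the result of \cite{HST}.

\begin{theorem}{\rm (\cite{CF}, \cite{Sak})}\label{NIL}
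Let $N$ be a simply connected nilpotent Lie group with a left-invariant complex structure $J$ and a lattice $\Gamma_{N}$.
Suppose that $J$ preserves the rational structure of the Lie algebra defined by $\Gamma_{N}$, or that $(N,J)$ is a complex Lie group.
Then the inclusion $\Lambda(N)\subset A(\Gamma_{N}\backslash N)$ is an $E_{1}$-isomorphism.
\end{theorem}

\section{Double complexes of solvmanifolds of splitting type}
We work with the following special case of \cite[Assumption 6.1]{Kg}.

\begin{Assumption}\label{ASS}
$N$, $J$ and $\Gamma_{N}$ are as in Theorem \ref{NIL}, and we are given the following data.
\begin{enumerate}
\item Commuting one-parameter groups $g_{1}^{x},\dots,g_{s}^{x}$ $(x\in\R)$ of holomorphic automorphisms of $N$ which are semi-simple on the Lie algebra, such that each $g_{j}=g_{j}^{1}$ preserves $\Gamma_{N}$.
\item A number $\tau$ with ${\rm Im}\,\tau>0$ such that no eigenvalue $c\ne 1$ of any $g_{j}^{\ast}$ on $\Lambda(N)$ belongs to $\exp(2\pi i\Z/\tau)$.
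\end{enumerate}
\end{Assumption}

\begin{remark}\label{TAU}
The condition (2) excludes only countably many $\tau$.
If all $g_{j}$ have finite order, then it holds for every $\tau$, since $\vert\exp(2\pi ik/\tau)\vert\ne 1$ for $k\ne 0$.
\end{remark}

We write the coordinates of $\C^{s}$ as $\zeta_{j}=x_{j}+\tau y_{j}$ with $x_{j},y_{j}\in\R$, and we put $\phi(\zeta)=g_{1}^{x_{1}}\cdots g_{s}^{x_{s}}$.
The solvable Lie group $G=\C^{s}\ltimes_{\phi}N$ has the multiplication
\[(\zeta,n)(\zeta',n')=(\zeta+\zeta',\,n\cdot\phi(\zeta)(n')).\]
The product complex structure is left-invariant, and $\Gamma=(\Z+\tau\Z)^{s}\ltimes_{\phi}\Gamma_{N}$ is a lattice.
The solvmanifold $\Gamma\backslash G$ is a holomorphic fibre bundle over $(\C/(\Z+\tau\Z))^{s}$ with fibre $\Gamma_{N}\backslash N$.
We regard forms on $\C^{s}$ and on $N$ as forms on $G$ by the two projections.

\begin{theorem}{\rm (\cite[Corollary 4.2]{Kd}, see also \cite[Theorem 6.3]{Kg})}\label{KAS}
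Let $B_{\Gamma}$ be the span of all $\Gamma$-invariant forms $h\,\eta\wedge\psi$, where $h$ is a holomorphic character of $\C^{s}$, $\eta\in\Lambda(\C^{s})$, and $\psi\in\Lambda(N)$ is a weight vector of $\phi$.
Then the inclusion $B_{\Gamma}\subset A(\Gamma\backslash G)$ induces an isomorphism on the $\db$-cohomology.
\end{theorem}

To compare this with the formulation in the references, let $\chi$ be the weight of $\psi$.
The form $h\psi$ is $\Gamma$-invariant exactly when $h\chi$ is trivial on $(\Z+\tau\Z)^{s}$.
In this case $h\chi$ is the unique unitary character whose quotient by $\chi$ is holomorphic.

Let $\Lambda(N)^{g}$ be the subcomplex of forms fixed by $g_{1}^{\ast},\dots,g_{s}^{\ast}$.

\begin{proposition}\label{MODEL}
Under Assumption \ref{ASS}, the inclusion
\[\Lambda(\C^{s})\otimes\Lambda(N)^{g}\subset A(\Gamma\backslash G)\]
is an $E_{1}$-isomorphism.
In particular, $\Gamma\backslash G$ is a $\ddb$-manifold if and only if $\Lambda(N)^{g}$ is a direct sum of dots and squares.
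\end{proposition}
\begin{proof}
Let $h=\exp(\sum a_{j}\zeta_{j})$ and $g_{j}^{\ast}\psi=c_{j}\psi$.
A non-zero form $h\,\eta\wedge\psi$ is $\Gamma$-invariant if and only if
\[e^{a_{j}\tau}=1\qquad\text{and}\qquad e^{a_{j}}c_{j}=1\]
for all $j$.
These equations imply $c_{j}\in\exp(2\pi i\Z/\tau)$, and so $c_{j}=1$ by the condition (2).
Then $a_{j}$ and $a_{j}\tau$ both belong to $2\pi i\Z$, and so $a_{j}=0$.
Conversely, the equations hold if $a_{j}=0$ and $c_{j}=1$.
Thus $B_{\Gamma}=\Lambda(\C^{s})\otimes\Lambda(N)^{g}$.

This double complex is stable under complex conjugation.
Hence Theorem \ref{KAS} also gives an isomorphism on the $\partial$-cohomology.
Since $\Lambda(\C^{s})$ consists of dots, the second assertion follows from Theorem \ref{STR}.
\end{proof}

\section{Blow-ups of a $4$-dimensional solvmanifold}\label{FOUR}
\subsection{The $\ddb$-lemma}
Let $N$ be $\C^{3}$ with the multiplication
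\[(a_{1},a_{2},a_{3})(z_{1},z_{2},z_{3})=(a_{1}+z_{1},\,a_{2}+z_{2},\,a_{3}+z_{3}+\bar a_{2}z_{1}).\]
The left translations are holomorphic, and $\Gamma_{N}=\Z[i]^{3}$ is a lattice for which the complex structure is rational.
We put $Y=\Gamma_{N}\backslash N$ and $F=\C/\Z[i]$.
The map $(z_{1},z_{2})\colon Y\to F\times F$ is a principal bundle with fibre $F$.
The left-invariant $(1,0)$-forms
\[\varphi_{1}=dz_{1},\qquad \varphi_{2}=dz_{2},\qquad \varphi_{3}=dz_{3}-\bar z_{2}dz_{1}\]
satisfy
\[d\varphi_{1}=d\varphi_{2}=0,\qquad d\varphi_{3}=\varphi_{1}\wedge\bar\varphi_{2}.\]

We have the one-parameter group of holomorphic automorphisms
\[g^{x}(z_{1},z_{2},z_{3})=(e^{\pi ix}z_{1},\,e^{\pi ix/2}z_{2},\,e^{\pi ix/2}z_{3}).\]
The element $g=g^{1}$ is given by $g(z_{1},z_{2},z_{3})=(-z_{1},iz_{2},iz_{3})$.
It has order $4$ and preserves $\Gamma_{N}$.
By Remark \ref{TAU}, Assumption \ref{ASS} holds with $s=1$ and any $\tau$.
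We denote the resulting solvmanifold by $X$.
Equivalently, $X$ is the quotient of $\C/(4\Z+\tau\Z)\times Y$ by the free action of $\Z/4\Z$ generated by $(\zeta,y)\mapsto(\zeta+1,g(y))$.
We identify $Y$ with the fibre $\{\zeta=0\}$ of $X$.

\begin{theorem}\label{XDD}
$X$ is a $4$-dimensional $\ddb$-manifold with trivial canonical bundle.
Its Hodge numbers are given by
\[\sum h^{p,q}(X)x^{p}y^{q}=(1+x)(1+y)(1+4xy+x^{3}+y^{3}+4x^{2}y^{2}+x^{3}y^{3}).\]
\end{theorem}
\begin{proof}
The form $d\zeta\wedge dz_{1}\wedge dz_{2}\wedge dz_{3}$ is $\Gamma$-invariant and trivializes the canonical bundle.

Consider the subcomplex $C=\bigwedge\langle\varphi_{1},\bar\varphi_{2},\varphi_{3}\rangle$.
Then $\Lambda(N)=C\otimes\overline{C}$ as double complexes.
The eigenvalues of $g^{\ast}$ on $\varphi_{1},\bar\varphi_{2},\varphi_{3}$ are $-1,-i,i$.
Hence the eigenspaces of $g^{\ast}$ on $C$ are
\begin{align*}
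C_{1}&=\langle 1,\ \bar\varphi_{2}\wedge\varphi_{3}\rangle,&
C_{-1}&=\langle \varphi_{1},\ \varphi_{1}\wedge\bar\varphi_{2}\wedge\varphi_{3}\rangle,\\
C_{-i}&=\langle \bar\varphi_{2},\ \varphi_{1}\wedge\varphi_{3}\rangle,&
C_{i}&=\langle \varphi_{3},\ \varphi_{1}\wedge\bar\varphi_{2}\rangle .
\end{align*}
Since $g^{\ast}$ acts on $\overline{C_{c}}$ by $\bar c=c^{-1}$, we have
\[\Lambda(N)^{g}=\bigoplus_{c^{4}=1}C_{c}\otimes\overline{C_{c}}.\]
All forms in $C_{1}$, $C_{-1}$ and $C_{-i}$ are closed, so the corresponding three summands consist of dots.
The summand $C_{i}\otimes\overline{C_{i}}$ is $4$-dimensional, and
\[\ddb(\varphi_{3}\wedge\bar\varphi_{3})=\pm\,\varphi_{1}\wedge\bar\varphi_{2}\wedge\bar\varphi_{1}\wedge\varphi_{2}\ne 0.\]
Thus it is a square.
By Proposition \ref{MODEL}, $X$ is a $\ddb$-manifold.
The dots in $\Lambda(N)^{g}$ are counted by
\[(1+xy)^{2}+(x+x^{2}y)(y+xy^{2})+(y+x^{2})(x+y^{2}),\]
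and this gives the Hodge numbers.
\end{proof}

\subsection{Blow-ups}
Let $S\subset Y$ be the preimage of the diagonal of $F\times F$.
It is a $2$-dimensional nilmanifold with the structure equations $d\varphi_{1}=0$ and $d\varphi_{3}=\varphi_{1}\wedge\bar\varphi_{1}$, that is, a primary Kodaira surface.
Its closed left-invariant $1$-forms are spanned by $\varphi_{1}$, $\bar\varphi_{1}$ and $\varphi_{3}+\bar\varphi_{3}$.
By Nomizu's theorem \cite{Nom}, we have $b_{1}(S)=3$.

\begin{theorem}\label{MAIN}
Let $n\ge 4$.
The manifold $M=X\times F^{n-4}$ is an $n$-dimensional $\ddb$-manifold with trivial canonical bundle.
Regard $S$ and $Y$ as submanifolds of $X\times\{0\}\subset M$.
\begin{enumerate}
\item The third Betti number of $\Bl_{S}M$ is odd, and so $\Bl_{S}M$ is not a $\ddb$-manifold.
\item If $n\ge 5$, then the Fr\"olicher spectral sequence of $\Bl_{Y}M$ does not degenerate at $E_{1}$.
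\end{enumerate}
Consequently, for $n$-dimensional compact complex manifolds, the $\ddb$-lemma is a bimeromorphic invariant if and only if $n\le 3$, and the $E_{1}$-degeneration is a bimeromorphic invariant if and only if $n\le 4$.
\end{theorem}
\begin{proof}
The assertion on $M$ follows from Theorem \ref{XDD}.

The codimension of $S$ is $n-2\ge 2$, and hence
\[b_{3}(\Bl_{S}M)=b_{3}(M)+b_{1}(S)=b_{3}(M)+3.\]
By the Hodge symmetry and decomposition, the odd-degree Betti numbers of a $\ddb$-manifold are even.
This proves (1).
For $n=4$, we have $b_{3}(X)=10$ and $b_{3}(\Bl_{S}X)=13$.

The direct summand $C_{i}\otimes 1$ of $\Lambda(N)$ is a zigzag of length $2$.
By Theorem \ref{NIL}, this zigzag occurs in $A(Y)$.
For $n\ge 5$ the codimension of $Y$ is at least $2$, so (2) follows from Theorem \ref{BLOW} and Theorem \ref{STR}.

The invariance in low dimensions is known (\cite{RYY}, \cite{YY}, \cite{Stb}), and we recall the reason.
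By the weak factorization theorem \cite{AKMW}, a bimeromorphic map of compact complex manifolds is a composition of blow-ups and blow-downs with smooth centres.
Points and curves are $\ddb$-manifolds, and the Fr\"olicher spectral sequence of every compact surface degenerates at $E_{1}$.
Hence Theorem \ref{BLOW} gives the invariance.
\end{proof}

\subsection{Generalized deformation}
Like the examples in \cite[Theorem 8.3]{Kg}, the solvmanifold $X$ has unobstructed generalized deformations.

\begin{proposition}
The generalized Kuranishi space of $X$ is smooth of dimension $1$.
\end{proposition}
\begin{proof}
Since the canonical bundle is trivial, the space of infinitesimal generalized deformations
\[H^{0}(X,{\textstyle\bigwedge^{2}}T_{1,0}X)\oplus H^{1}(X,T_{1,0}X)\oplus H^{2}(X,{\mathcal O})\]
has dimension $h^{2,0}+h^{3,1}+h^{0,2}=1$.
Consider the metric $d\zeta d\bar\zeta+\sum\varphi_{j}\bar\varphi_{j}$, which is locally a product.
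The element $\epsilon=\frac{\partial}{\partial\zeta}\otimes d\bar\zeta$ is harmonic, and its Schouten bracket with itself is $0$.
Hence the Kuranishi series (see \cite[Section 4.1]{Kg}) is $t\epsilon$, and the obstruction vanishes.
\end{proof}

\section{Zigzags of blow-ups}
\subsection{Nilmanifolds in powers of $X$}
For $L\ge 1$, let $S_{L}\subset Y^{L}\subset X^{L}$ be the submanifold defined by the equations
\[z_{2}^{(j+1)}=z_{1}^{(j)}\quad\text{in }F\qquad(1\le j\le L-1),\]
where the upper index refers to the factor of $Y^{L}$.
It is a nilmanifold of dimension $2L+1$ with a rational complex structure.
The forms $\xi_{0}=\varphi_{2}^{(1)}$, $\xi_{j}=\varphi_{1}^{(j)}$ and $v_{j}=\varphi_{3}^{(j)}$ $(1\le j\le L)$ are a basis of its left-invariant $(1,0)$-forms, and
\[d\xi_{j}=0,\qquad dv_{j}=\xi_{j}\wedge\bar\xi_{j-1}.\]
We put
\[(a_{j},w_{j})=\begin{cases}(\xi_{j},v_{j})&\text{for $j$ even,}\\ (\bar\xi_{j},\bar v_{j})&\text{for $j$ odd,}\end{cases}\]
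where $w_{0}$ is omitted.
Then $da_{j}=0$ and $dw_{j}=a_{j}\wedge a_{j-1}$.
This form has bidegree $(1,1)$.
Hence $dw_{j}=\partial w_{j}$ for $j$ odd, and $dw_{j}=\db w_{j}$ for $j$ even.

Consider the double complex
\[D=\textstyle\bigwedge\langle a_{0},\dots,a_{L},w_{1},\dots,w_{L}\rangle .\]
The double complex of left-invariant forms on $S_{L}$ is $D\otimes\overline{D}$, and $D\otimes 1$ is a direct summand of it.
By Theorem \ref{NIL}, every zigzag which occurs in $D$ occurs in $A(S_{L})$.

\begin{lemma}\label{PATH}
Let $\ell\ge 1$, $p\in\{0,1\}$ and $p+\ell\le L$.
Then $D$ has a direct summand which is a zigzag of length $\ell+1$, whose first arrow has any prescribed direction and has the label $\partial$ if $p=0$ and $\db$ if $p=1$.
In particular, $A(S_{L})$ contains a translate of every zigzag of length at most $L$.
\end{lemma}
\begin{proof}
Let $e_{0},\dots,e_{L}$ be the standard basis of $\Z^{L+1}$.
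We give $a_{j}$ the weight $e_{j}$ and $w_{j}$ the weight $e_{j-1}+e_{j}$.
Both differentials preserve weights, so each weight space $D_{\lambda}$ is a direct summand of $D$.
We take
\[\lambda=\sum_{j=0}^{\ell}\lambda_{j}e_{p+j},\]
where $\lambda_{0}=\lambda_{\ell}=1$ and, for $0<j<\ell$, we put $\lambda_{j}=1$ for $j$ odd and $\lambda_{j}=2$ for $j$ even.

A monomial of weight $\lambda$ involves only $a_{p},\dots,a_{p+\ell}$ and $w_{p+1},\dots,w_{p+\ell}$.
Let $t_{j}\in\{0,1\}$ be the exponent of $w_{p+j}$, and put $t_{0}=t_{\ell+1}=0$.
The exponent of $a_{p+j}$ is $\lambda_{j}-t_{j}-t_{j+1}$, and it must be $0$ or $1$.
This is automatic for $j=0$ and $j=\ell$.
Thus the monomials of weight $\lambda$ correspond to the sequences $(t_{1},\dots,t_{\ell})$ such that, for $0<j<\ell$,
\begin{equation}\label{ADM}
t_{j}+t_{j+1}\le 1\quad(j\text{ odd}),\qquad t_{j}+t_{j+1}\ge 1\quad(j\text{ even}).
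\end{equation}
Put $s_{j}=t_{j}$ for $j$ odd and $s_{j}=1-t_{j}$ for $j$ even.
Then (\ref{ADM}) becomes
\[s_{1}\le s_{2}\le\dots\le s_{\ell}.\]
Hence $D_{\lambda}$ has a basis $m_{0},\dots,m_{\ell}$, where $m_{k}$ is the monomial with $s_{1}=\dots=s_{k}=0$ and $s_{k+1}=\dots=s_{\ell}=1$.

The differential of a monomial is a sum of terms, each obtained by changing one $t_{j}$ from $1$ to $0$.
Such a term has coefficient $\pm1$ if the new sequence satisfies (\ref{ADM}).
Otherwise it contains a repeated factor and vanishes.
Two of the monomials $m_{0},\dots,m_{\ell}$ differ in exactly one $t_{j}$ if and only if they are consecutive.
The monomials $m_{k-1}$ and $m_{k}$ differ in $t_{k}$.
The one with $t_{k}=1$ is $m_{k-1}$ for $k$ odd and $m_{k}$ for $k$ even.
Therefore $D_{\lambda}$ is
\[m_{0}\rightarrow m_{1}\leftarrow m_{2}\rightarrow\cdots .\]
The $k$-th arrow comes from $dw_{p+k}$, so it is $\partial$ for $p+k$ odd and $\db$ for $p+k$ even.

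For the other direction, we exchange the values $1$ and $2$ of $\lambda_{j}$ for $0<j<\ell$, and we put $s_{j}=1-t_{j}$ for $j$ odd and $s_{j}=t_{j}$ for $j$ even.
The conditions again become $s_{1}\le\dots\le s_{\ell}$.
The same argument gives $m_{0}\leftarrow m_{1}\rightarrow m_{2}\leftarrow\cdots$ with the same labels.
Finally, the constants form a dot.
\end{proof}

\subsection{Blow-ups}
\begin{theorem}\label{UNIV}
Let $Z_{1},\dots,Z_{m}$ be any zigzags, with repetitions allowed.
Then there are integers $k,n\ge 1$ and a nilmanifold $W\subset X^{n}$, which is a complex submanifold of codimension at least $2$, such that
\[Z_{1}[k]\oplus\dots\oplus Z_{m}[k]\]
is a direct summand of $A(\Bl_{W}X^{n})$.
Here $X^{n}$ is a $\ddb$-manifold with trivial canonical bundle.
\end{theorem}
\begin{proof}
Let $L$ be the maximum of the lengths of the $Z_{j}$.
By Lemma \ref{PATH}, $A(S_{L})$ contains a translate $Z_{j}'$ of each $Z_{j}$.
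For $k$ large, each $Z_{j}[k-1]$ is the translate of $Z_{j}'$ by a bidegree $(p_{j},q_{j})$ with $p_{j},q_{j}\ge 1$.
Take an integer $b$ larger than $m$ and larger than all $p_{j}$ and $q_{j}$.
Then $A(F^{b})$ has $\binom{b}{p_{j}}\binom{b}{q_{j}}\ge m$ dots of bidegree $(p_{j},q_{j})$.

We embed $F$ in $X$ as a fibre of $Y\to F\times F$, and we put
\[W=S_{L}\times F^{b}\subset X^{L+b}.\]
Its codimension is $2L-1+3b\ge 2$.
By the K\"unneth formula, each $Z_{j}[k-1]$ has multiplicity at least $m$ in $A(W)$.
By Theorem \ref{BLOW}, each $Z_{j}[k]$ has multiplicity at least $m$ in $A(\Bl_{W}X^{L+b})$.
\end{proof}

\begin{corollary}\label{PAGE}
For every $r\ge 2$, the blow-up of the $\ddb$-manifold $X^{2r-1}$ along $S_{2r-1}$ has a non-zero Fr\"olicher differential $d_{r}$.
\end{corollary}
\begin{proof}
By Lemma \ref{PATH} with $p=0$ and $\ell=L=2r-1$, the double complex $A(S_{2r-1})$ contains a zigzag of length $2r$.
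The codimension is $4r-3\ge 2$, so we can apply Theorem \ref{BLOW} and Theorem \ref{STR}.
\end{proof}

\begin{remark}
Nilmanifolds with $d_{r}\ne 0$ for arbitrary $r$ were constructed by Bigalke and Rollenske \cite{BR}, also from a chain of structure equations.
The feature of $S_{L}$ needed here is that it lies in a power of $Y$.
Theorem \ref{UNIV} prescribes only a direct summand.
The blow-up contains other zigzags as well.
\end{remark}

\section{Simply connected case}\label{SSC}
For a double complex, the Bott--Chern and Aeppli cohomologies are
\[H_{BC}=\frac{{\rm Ker}\,\partial\cap{\rm Ker}\,\db}{{\rm Im}\,\ddb},\qquad H_{A}=\frac{{\rm Ker}\,\ddb}{{\rm Im}\,\partial+{\rm Im}\,\db}.\]
Let $\K$ be the kernel of the natural map $H_{BC}\to H_{A}$.
It is additive in direct sums and vanishes on dots and squares.
On a zigzag of length at least $2$, it is spanned by the targets of the arrows, and so it is non-zero.
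Hence a compact complex manifold $M$ is a $\ddb$-manifold if and only if $\K(M)=\K(A(M))$ is $0$.

\begin{lemma}\label{KK}
Let $f\colon M'\to M$ be a surjective holomorphic map between connected compact complex threefolds.
Then $f^{\ast}\colon\K(M)\to\K(M')$ is injective.
If $f$ is a modification, then $f^{\ast}$ is bijective with inverse $f_{\ast}$.
\end{lemma}
\begin{proof}
The Bott--Chern cohomology can be computed by currents, and $f_{\ast}f^{\ast}$ is the multiplication by the degree of $f$.
This gives the injectivity.
The zigzags of points and curves are dots.
By Theorem \ref{BLOW} and the weak factorization theorem \cite{AKMW}, $\dim\K$ is a bimeromorphic invariant of threefolds.
This gives the second assertion.
\end{proof}

\begin{theorem}\label{SC}
There is a simply connected $3$-dimensional $\ddb$-manifold $M$ which contains a smooth compact surface $S'$ with $b_{1}(S')=3$.
\end{theorem}
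\begin{proof}
Let $S\subset Y$ and $g$ be as in Section \ref{FOUR}.
The quotient $Y/\langle g\rangle$ has quotient singularities, along a set of dimension at most $1$.
For $k=1,2,3$, the map $g^{k}$ does not preserve the diagonal of $F\times F$, and so $g^{k}(S)\ne S$.
Hence $S$ is mapped bimeromorphically onto its image in $Y/\langle g\rangle$.
By Hironaka's resolution and embedded resolution, there is a resolution $M\to Y/\langle g\rangle$ in which the strict transform $S'$ of this image is smooth.
Since $S'$ is bimeromorphic to $S$, we have $b_{1}(S')=3$.

We show that $\K(M)=0$.
Taking invariants of a finite group is exact.
Hence, by Theorem \ref{NIL}, the inclusion $\Lambda(N)^{g}\subset A(Y)^{g}$ is an $E_{1}$-isomorphism.
By the proof of Theorem \ref{XDD}, all zigzags in $A(Y)^{g}$ are therefore dots, and
\[\K(Y)^{g}=\K(A(Y)^{g})=0.\]
Let $q\colon Y\dashrightarrow M$ be the natural meromorphic map.
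By resolving its graph, we obtain a smooth threefold $\tilde Y$, a modification $\pi\colon\tilde Y\to Y$ and a surjective holomorphic map $f=q\circ\pi\colon\tilde Y\to M$.
Let $[\alpha]\in\K(M)$.
By Lemma \ref{KK}, we have $f^{\ast}[\alpha]=\pi^{\ast}\kappa$ with $\kappa=[\pi_{\ast}f^{\ast}\alpha]\in\K(Y)$.
The current $\pi_{\ast}f^{\ast}\alpha$ is the integrable form which equals $q^{\ast}\alpha$ outside a proper analytic subset.
Since $q\circ g=q$, it is $g$-invariant.
Thus $\kappa\in\K(Y)^{g}=0$.
By the injectivity of $f^{\ast}$, we have $[\alpha]=0$.

It remains to compute the fundamental group.
We have $Y/\langle g\rangle=\Pi\backslash\C^{3}$ for $\Pi=\Gamma_{N}\rtimes\langle g\rangle$.
By \cite{Ar}, the fundamental group of this space is the quotient of $\Pi$ by the subgroup generated by the elements which have fixed points.
For $\gamma=(a_{1},a_{2},a_{3})\in\Gamma_{N}$, the element $\gamma g$ acts by
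\[(z_{1},z_{2},z_{3})\mapsto(-z_{1}+a_{1},\ iz_{2}+a_{2},\ iz_{3}-\bar a_{2}z_{1}+a_{3}).\]
The linear part has the eigenvalues $-1,i,i$, so this affine map has a fixed point.
The elements $\gamma g$ generate $\Pi$, and hence $Y/\langle g\rangle$ is simply connected.
A resolution of quotient singularities does not change the fundamental group (\cite[Theorem 7.8]{Kol}).
Thus $M$ is simply connected.
\end{proof}

The dimension $3$ is the smallest possible, since proper submanifolds of surfaces are K\"ahler.

\begin{corollary}\label{SCB}
For every $n\ge 4$, there is a simply connected $n$-dimensional $\ddb$-manifold whose blow-up along a smooth surface is not a $\ddb$-manifold.
\end{corollary}
\begin{proof}
We blow up $M\times\PP^{n-3}$ along $S'\times\{{\rm pt}\}$.
As in the proof of Theorem \ref{MAIN}, the third Betti number becomes odd.
\end{proof}

\section{Higher step case}
Let $U_{m}$ be the group of unipotent upper triangular $m\times m$ matrices.
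Let $P$ be the Chevalley--Eilenberg complex of the complex Lie algebra of $U_{m}(\C)$.
It is the exterior algebra on generators $x_{kl}$ $(k<l)$ with
\[dx_{kl}=-\sum_{k<j<l}x_{kj}\wedge x_{jl}.\]
We give $x_{kl}$ the weight $e_{k}-e_{l}\in\Z^{m}$, and we write $P=\bigoplus P_{\lambda}$ for the weight decomposition.

\begin{theorem}{\rm (\cite[Section 5]{Kos})}\label{KOS}
Every weight which occurs in the cohomology of $P$ has multiplicity one in $P$.
In other words, each $P_{\lambda}$ is either $1$-dimensional or acyclic.
\end{theorem}

Let $u$ be a root of $t^{4}+t+1$.
It is a unit of $\Z[u]$.
The polynomial has no real root, and we denote its roots in $\C$ by $u_{1}$, $u_{2}$, $u_{3}=\bar u_{1}$, $u_{4}=\bar u_{2}$.

\begin{lemma}\label{UNIT}
For integers $n_{1},\dots,n_{4}$, we have $u_{1}^{n_{1}}u_{2}^{n_{2}}u_{3}^{n_{3}}u_{4}^{n_{4}}=1$ if and only if $n_{1}=n_{2}=n_{3}=n_{4}$.
\end{lemma}
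\begin{proof}
The polynomial is irreducible modulo $2$.
Modulo $3$, it is the product of $t-1$ and the irreducible cubic $t^{3}+t^{2}+t+2$.
Hence its Galois group contains a $4$-cycle and a $3$-cycle, and so it is the symmetric group $\mathfrak S_{4}$.
The relations form an $\mathfrak S_{4}$-stable subgroup $R\subset\Z^{4}$ which contains $(1,1,1,1)$.
The representation $\Q^{4}/\Q(1,1,1,1)$ is irreducible.
If $R$ contained a non-constant vector, then we would have $R\otimes\Q=\Q^{4}$, and $u$ would be a root of unity.
This is impossible, since the Galois group is not abelian.
\end{proof}

Let $N=U_{m}(\C)\times U_{m}(\C)$.
The embeddings $u\mapsto u_{1}$ and $u\mapsto u_{2}$ make $\Z[u]$ a lattice in $\C^{2}$, and so they make $\Gamma_{N}=U_{m}(\Z[u])$ a lattice in $N$.
For $1\le j\le m$, let $g_{j}^{x}$ act on the $k$-th factor of $N$ by the conjugation with
\[{\rm diag}(1,\dots,1,e^{x\log u_{k}},1,\dots,1),\]
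where the non-trivial entry is in the $j$-th place and the logarithms are fixed.
Since $u$ is a unit, $g_{j}$ preserves $\Gamma_{N}$.
By Remark \ref{TAU}, we can choose $\tau$ so that Assumption \ref{ASS} holds with $s=m$.
We denote the resulting solvmanifold by $X_{m}$.

\begin{theorem}\label{HIGH}
For every $m$, the solvmanifold $X_{m}$ is a $\ddb$-manifold.
Consequently, every finitely generated torsion-free nilpotent group is a subgroup of the fundamental group of a $\ddb$-solvmanifold.
\end{theorem}
\begin{proof}
We have $\Lambda(N)=P^{(1)}\otimes P^{(2)}\otimes P^{(3)}\otimes P^{(4)}$, where each factor is a copy of $P$.
The first two factors consist of the holomorphic forms on the two copies of $U_{m}(\C)$, with the differential $\partial$.
The last two are their conjugates, with the differential $\db$.
The map $g_{j}^{\ast}$ acts on $P_{\lambda}^{(k)}$ by $u_{k}^{\lambda_{j}}$.
By Lemma \ref{UNIT}, we have
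\begin{equation}\label{DIAG}
\Lambda(N)^{g}=\bigoplus_{\lambda}\bigl(P_{\lambda}^{(1)}\otimes P_{\lambda}^{(2)}\bigr)\otimes\bigl(P_{\lambda}^{(3)}\otimes P_{\lambda}^{(4)}\bigr).
\end{equation}

We apply Theorem \ref{KOS}.
If $P_{\lambda}$ is $1$-dimensional, then the summand is a dot.
Otherwise it is the tensor product of an acyclic $\partial$-complex and an acyclic $\db$-complex.
An acyclic complex of vector spaces is a direct sum of complexes $\C\xrightarrow{\cong}\C$, so this tensor product is a direct sum of squares.
By Proposition \ref{MODEL}, $X_{m}$ is a $\ddb$-manifold.

Every finitely generated torsion-free nilpotent group embeds in $U_{m}(\Z)$ for some $m$ (\cite{Je}), and $U_{m}(\Z)\subset\pi_{1}(X_{m})$.
\end{proof}

\begin{theorem}\label{QUOT}
There is a holomorphic submersion, whose fibres are complex tori, from the $\ddb$-manifold $X_{4}$ onto a solvmanifold $X_{4}'$ whose Fr\"olicher spectral sequence does not degenerate at $E_{1}$.
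\end{theorem}
\begin{proof}
Let $m=4$, and let $N'$ be the quotient of $N$ by its centre $\C^{2}$.
The image of $\Gamma_{N}$ is a lattice in $N'$, and the groups $g_{j}^{x}$ act on $N'$.
Since $\Lambda(N')\subset\Lambda(N)$, Assumption \ref{ASS} holds with the same $\tau$.
We obtain a solvmanifold $X_{4}'$ and a holomorphic submersion $X_{4}\to X_{4}'$ with fibre $\C^{2}/\Z[u]$.

The formula (\ref{DIAG}) holds for $N'$, with $P$ replaced by the subalgebra $Q$ generated by the $x_{kl}$ other than $x_{14}$.
For $\lambda=e_{1}-e_{4}$, we have
\[Q_{\lambda}=\langle x_{12}\wedge x_{24},\ x_{13}\wedge x_{34},\ x_{12}\wedge x_{23}\wedge x_{34}\rangle,\]
and $d(x_{12}\wedge x_{24})=x_{12}\wedge x_{23}\wedge x_{34}$.
Hence $Q_{\lambda}$ is the direct sum of a $1$-dimensional complex and a complex $\C\xrightarrow{\cong}\C$.
In the summand of weight $\lambda$ in (\ref{DIAG}), we take the latter in the first factor and the former in the other three factors.
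This gives a zigzag of length $2$ which is a direct summand of $\Lambda(N')^{g}$.
By Proposition \ref{MODEL} and Theorem \ref{STR}, we have $d_{1}\ne 0$ on $X_{4}'$.
\end{proof}

\begin{thebibliography}{40}
\bibitem{AKMW} D. Abramovich, K. Karu, K. Matsuki, J. W{\l}odarczyk, Torification and factorization of birational maps. J. Amer. Math. Soc. {\bf 15} (2002), 531--572.
\bibitem{Al} L. Alessandrini, Proper modifications of generalized $p$-K\"ahler manifolds. J. Geom. Anal. {\bf 27} (2017), 947--967.
\bibitem{AK} D. Angella, H. Kasuya, Bott--Chern cohomology of solvmanifolds. Ann. Global Anal. Geom. {\bf 52} (2017), 363--411.
\bibitem{ASTT} D. Angella, T. Suwa, N. Tardini, A. Tomassini, Note on Dolbeault cohomology and Hodge structures up to bimeromorphisms. Complex Manifolds {\bf 7} (2020), 194--214.
\bibitem{Ar} M. A. Armstrong, The fundamental group of the orbit space of a discontinuous group. Proc. Cambridge Philos. Soc. {\bf 64} (1968), 299--301.
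\bibitem{BR} L. Bigalke, S. Rollenske, Erratum to: The Fr\"olicher spectral sequence can be arbitrarily non-degenerate. Math. Ann. {\bf 358} (2014), 1119--1123.
\bibitem{CF} S. Console, A. Fino, Dolbeault cohomology of compact nilmanifolds. Transform. Groups {\bf 6} (2001), 111--124.
\bibitem{DGMS} P. Deligne, P. Griffiths, J. Morgan, D. Sullivan, Real homotopy theory of K\"ahler manifolds. Invent. Math. {\bf 29} (1975), 245--274.
\bibitem{H} K. Hasegawa, Minimal models of nilmanifolds. Proc. Amer. Math. Soc. {\bf 106} (1989), 65--71.
\bibitem{HST} K. Hasegawa, L. Sillari, A. Tomassini, Invariant forms compute the Dolbeault cohomology of complex nilmanifolds. arXiv:2607.26786.
\bibitem{Je} S. A. Jennings, The group ring of a class of infinite nilpotent groups. Canad. J. Math. {\bf 7} (1955), 169--187.
\bibitem{Kd} H. Kasuya, Techniques of computations of Dolbeault cohomology of solvmanifolds. Math. Z. {\bf 273} (2013), 437--447.
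\bibitem{KH} H. Kasuya, Hodge symmetry and decomposition on non-K\"ahler solvmanifolds. J. Geom. Phys. {\bf 76} (2014), 61--65.
\bibitem{Kg} H. Kasuya, Generalized deformations and holomorphic Poisson cohomology of solvmanifolds. Ann. Global Anal. Geom. {\bf 51} (2017), 155--177.
\bibitem{KQ} M. Khovanov, Y. Qi, A faithful braid group action on the stable category of tricomplexes. SIGMA {\bf 16} (2020), Paper No. 019.
\bibitem{Kol} J. Koll\'ar, Shafarevich maps and plurigenera of algebraic varieties. Invent. Math. {\bf 113} (1993), 177--215.
\bibitem{Kos} B. Kostant, Lie algebra cohomology and the generalized Borel--Weil theorem. Ann. of Math. (2) {\bf 74} (1961), 329--387.
\bibitem{Me} L. Meng, The heredity and bimeromorphic invariance of the $\ddb$-lemma property. C. R. Math. Acad. Sci. Paris {\bf 359} (2021), 645--650.
\bibitem{Nom} K. Nomizu, On the cohomology of compact homogeneous spaces of nilpotent Lie groups. Ann. of Math. (2) {\bf 59} (1954), 531--538.
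\bibitem{RYY} S. Rao, S. Yang, X. Yang, Dolbeault cohomologies of blowing up complex manifolds. J. Math. Pures Appl. (9) {\bf 130} (2019), 68--92.
\bibitem{Sak} Y. Sakane, On compact complex parallelisable solvmanifolds. Osaka J. Math. {\bf 13} (1976), 187--212.
\bibitem{SY} H. Sawai, T. Yamada, Lattices on Benson--Gordon type solvable Lie groups. Topology Appl. {\bf 149} (2005), 85--95.
\bibitem{ST} T. Sferruzza, A. Tomassini, Dolbeault and Bott--Chern formalities: deformations and $\ddb$-lemma. J. Geom. Phys. {\bf 175} (2022), Paper No. 104470.
\bibitem{Stb} J. Stelzig, The double complex of a blow-up. Int. Math. Res. Not. IMRN (2021), no. 14, 10731--10744.
\bibitem{Sts} J. Stelzig, On the structure of double complexes. J. Lond. Math. Soc. (2) {\bf 104} (2021), 956--988.
\bibitem{YY} S. Yang, X. Yang, Bott--Chern blow-up formulae and the bimeromorphic invariance of the $\ddb$-lemma for threefolds. Trans. Amer. Math. Soc. {\bf 373} (2020), 8885--8909.
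\end{thebibliography}
\end{document}
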